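\documentclass[11pt]{llncs}

\usepackage{amsmath,amssymb}

\allowdisplaybreaks
\def\htab{\hspace*{2em}}
\def\dist{\mathrm{dist}}
\def\poly{\mathrm{poly}}
\def\ENP{\mathsf{E}^{\mathsf{NP}}}
\def\NTIME{\mathsf{NTIME}}
\def\cube{\{0,1\}^d}

\newtheorem{fact}{Fact}

\begin{document}

\title{Beating Exhaustive Search for SAT with $n^{1+\delta}$ Wires}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
We give a deterministic algorithm that counts the solutions of any
system of Boolean constraints of arity $n^{1-\gamma}$ and total length
$n^{1+\delta}$ in time $2^{n-n^{1-O(\delta^{3/2})}}$, for fixed
$\gamma>0$ and small $\delta>0$.
It yields \#SAT algorithms faster than exhaustive search, and lower bounds
for $\ENP$, in two models: depth-$D$ circuits with arbitrary symmetric
gates and $n^{1+\Omega(1/D^3)}$ wires, and oblivious branching programs
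of width $2^{n^{1-\epsilon}}$ and length $n^{1+\delta}$.
To our knowledge, the best previous lower bounds were
$n^{1+2^{-\Theta(D)}}$ wires, even for majority gates, and length
$\Omega(n\log^2 n)$, even for polynomial width.
\end{abstract}

\section{Introduction}

A central question about the satisfiability problem (SAT) is how much of
exhaustive search can be avoided, and whether randomness is needed to
avoid it.
For 3-SAT on $n$ variables, the fastest algorithms were for a long time
randomized~\cite{PPSZ05,Her14}.
Deterministic algorithms followed them with time
$O(1.3334^n)$ by Moser and Scheder~\cite{MS11},
$O(1.3303^n)$ by Makino, Tamaki and Yamamoto~\cite{MTY11},
and $O(1.32793^n)$ by Liu~\cite{Liu18}.
In October 2026, preprints by OpenAI~\cite{Ope26} and by
Claude~\cite{Cla26} announced deterministic algorithms with time
$2^{o(n)}$, refuting the Exponential Time Hypothesis.
See also Mazor and Pass~\cite{MP26}.

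These algorithms are not limited to clauses.
A \emph{constraint system} is a list of arbitrary Boolean functions
$f_1,\dots,f_m$, where $f_i$ reads a set $S_i$ of variables.
Its \emph{arity} is $\max_i|S_i|$, and its \emph{length} is
$L=\sum_i|S_i|$.
For arity at most $n^{9/10}$ and $L\geq n$, the new algorithms take time
$2^{O(L/\sqrt{\log L})}$; see~\cite[Theorem~D.1]{Ope26} and~\cite{SS26}.
This bound charges for every occurrence of a variable, and it is below
$2^n$ only when $L=O(n\sqrt{\log n})$.
For $k$-CNF formulas, sparsification~\cite{IPZ01} removes the excess
occurrences, but no such tool is known for circuits or branching programs.

What can be done when each variable is read polynomially many times?
The question also matters for lower bounds, since Williams~\cite{Wil13}
showed that a slightly faster SAT algorithm for a class of circuits gives
a lower bound against that class.
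Two well-studied models have resisted at just this point.

The first is threshold circuits of constant depth $D$.
Impagliazzo, Paturi and Saks~\cite{IPS97} proved that parity needs
$n^{1+2^{-O(D)}}$ wires, and Chen, Santhanam and Srinivasan~\cite{CSS18}
gave a randomized SAT algorithm for circuits with $n^{1+2^{-O(D)}}$ wires.
More is known for depths two and three (see, e.g.,~\cite{KW16}), but for
large $D$ the exponential decay in $D$ has remained.
The second model is oblivious branching programs.
Alon and Maass~\cite{AM88} proved superlinear bounds on their length, and
Babai, Nisan and Szegedy~\cite{BNS92} reached $\Omega(n\log^2n)$.
We know of no better bound for a function in
$\ENP=\mathsf{DTIME}(2^{O(n)})^{\mathsf{NP}}$, even when the width is an
arbitrary polynomial.

\subsection*{Our Contribution}

We show that the dependence on the number of occurrences can be made much
weaker.
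All algorithms below are deterministic.

\begin{theorem}\label{theo:main}
For every $0<\gamma<1$ there are $c,\delta_0>0$ such that the following
holds for every constant $0<\delta\leq\delta_0$.
The solutions of a constraint system of arity at most $n^{1-\gamma}$ and
length at most $n^{1+\delta}$ can be counted in time
\[
 O\!\left(2^{\,n-n^{1-c\delta^{3/2}}}\right).
\]
\end{theorem}

Two features of the saving $n^{1-c\delta^{3/2}}$ are essential.
It does not shrink to $n/a$ for arity $a$, and its loss
$n^{c\delta^{3/2}}$ is an arbitrarily small power of the density
$n^\delta$ when $\delta$ is small.
The saving can therefore pay for guessing many intermediate values of a
computation.
In contrast, the elementary method of finding variables that share no
constraint saves only about $n^{1-\delta}/a$.
At lower densities our algorithm is subexponential.

\begin{theorem}\label{theo:subexp}
Fix $0<\gamma<1$, and let $\Delta\geq1$ satisfy
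$\log\Delta=o((\log n)^{1/3})$.
The solutions of a constraint system of arity at most $n^{1-\gamma}$ and
length at most $\Delta n$ can be counted in time $2^{o(n)}$.
\end{theorem}

We apply these results to the two models above.
A \emph{general circuit} on $n$ inputs may use any Boolean function as a
gate of fan-in at most $\sqrt n$.
A gate of larger fan-in computes $g(\sum_jw_jy_j)$, where the $y_j$ are
its inputs, $g$ is arbitrary, and the $w_j$ are integers with
$|w_j|\leq2^{n^{1/4}}$.
In particular, all symmetric gates are allowed, such as AND, OR,
MOD$_m$ and majority.

\begin{theorem}\label{theo:circuit}
There is $c_0>0$ such that, for every constant $D\geq1$ and
$\delta=c_0/D^3$, the satisfying assignments of a general circuit of depth
$D$ with at most $n^{1+\delta}$ wires can be counted in time
$O(2^{n-n^{1-\delta}})$.
\end{theorem}

\begin{theorem}\label{theo:bp}
For every $0<\epsilon<1$ there is $\delta>0$ such that the satisfying
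assignments of an oblivious branching program of width at most
$2^{n^{1-\epsilon}}$ and length at most $n^{1+\delta}$ can be counted in
time $O(2^{n-n^{1-\epsilon/4}})$.
If the length is $n\cdot2^{o((\log n)^{1/3})}$, the time is $2^{o(n)}$.
\end{theorem}

\begin{theorem}\label{theo:lower}
There are a language $H\in\ENP$ and $c_1>0$ with the following properties.
\begin{enumerate}
\item[(i)] For every $D\geq1$, the language $H$ has no general circuits of
depth $D$ with $n^{1+c_1/D^3}$ wires.
\item[(ii)] For every $0<\epsilon<1$ there is $\delta>0$ such that $H$ has
no oblivious branching programs of width $2^{n^{1-\epsilon}}$ and length
$n^{1+\delta}$.
\end{enumerate}
Both statements hold for infinitely many input lengths $n$.
\end{theorem}

As far as we know, (i) is the first wire lower bound for majority circuits
and a function in $\ENP$ whose excess exponent decays only polynomially
with the depth, and (ii) is the first polynomial time--space tradeoff for
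oblivious programs that decide a language in $\ENP$.

We also state the limits of these results.
They do not improve the running time of~\cite{Ope26,Cla26} for 3-SAT.
The hard functions of~\cite{IPS97,BNS92} are in $\mathsf{P}$, whereas ours
is in $\ENP$, and~\cite{IPS97,CSS18} do not restrict weights as we do.
Chen and Tell~\cite{CT19} showed that bounds of the strength of (i) for
certain $\mathsf{NC}^1$-complete problems would separate $\mathsf{TC}^0$
from $\mathsf{NC}^1$.
No such separation follows from our theorem.

The proof places the variables and constraints on a hypercube of dimension
$\Theta(\log n)$.
Once a few linear forms are known, each constraint can recover its inputs
from variables placed near it.
We then slice the hypercube according to the Hamming distance from a center.
A pair of nearby points is at almost equal distances from all but a
polynomially small fraction of the centers.
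Hence every term in the expansion of the product of the constraints has a
center for which very few reads jump over a thick slice.
We enumerate the variables inside that slice.
Each of them costs one bit, however often it is read, and the two
remaining sides are almost independent.

Several ingredients come from earlier work.
The plan of writing the count as a signed sum, and evaluating different
terms along different cuts, is that of~\cite{Ope26,Cla26};
our knowledge of it follows the account in~\cite{Maj26}.
Lemma~\ref{lemm:shift} is an instance of interpolation on the middle
Hamming weights, as in Alman and Williams~\cite{AW17}.
Decompositions of the identity matrix also appear
in~\cite{Ope26,ALPPW26}, and we claim no novelty for this lemma.
Assigning each monomial to a party in whose variables it has low degree
goes back to~\cite{BGKL03} and is used in~\cite{CLP17}.
Finding separated sets by a random projection is familiar
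from~\cite{ARV09}, and guessing the values of a few gates from~\cite{Val77}.
Our contribution is the use of thick slices over all centers, which makes
repeated reads cheap, together with its consequences.
No proof below depends on the 2026 preprints.

\section{Preliminaries}

Logarithms are binary.
Let $\varphi=(f_1,\dots,f_m)$ be a constraint system over
$x_1,\dots,x_n$, where $f_i:\{0,1\}^{S_i}\to\{0,1\}$ is given by its truth
table and $\emptyset\neq S_i\subseteq\{1,\dots,n\}$.
Its number of solutions is
\[
 \#\varphi=\sum_{x\in\{0,1\}^n}\prod_{i=1}^mf_i(x_{S_i}).
\]
A \emph{read} is a pair $(i,j)$ with $j\in S_i$.
We write $\tilde f_i$ for the multilinear polynomial that agrees with $f_i$
on Boolean inputs.
It can be evaluated at any point with $2^{|S_i|}\poly(|S_i|)$ arithmetic
operations.

The number of wires of a circuit is the sum of the fan-ins of its gates.
The functions at the gates of a general circuit, including the functions
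$g$, are given by tables.
An \emph{oblivious branching program} of length $T$ and width $W$ consists
of a sequence of $T$ variables, a set of $W$ states with a start state and
some accepting states, and $T$ transition tables.
Step $p$ reads the $p$-th variable of the sequence and updates the state
according to the $p$-th table.

We use the following standard estimates.

\begin{fact}\label{fact:tail}
A sum of at most $r$ independent uniform signs exceeds $y$ in absolute
value with probability at most $2\exp(-y^2/(2r))$.
For $d\geq1$ and $0\leq j\leq d$,
\[
 \frac{2^{-4(j-d/2)^2/d}}{d+1}\leq2^{-d}\binom dj\leq\frac1{\sqrt d}.
\]
\end{fact}

A polynomial of low degree is determined on Boolean points by its values
at points of low weight.
Below, $1_U$ is the indicator vector of $U$.

\begin{fact}[M\"obius inversion]\label{fact:mobius}
Let $p$ be a polynomial of degree at most $e$ in $N$ variables.
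For every $\xi\in\{0,1\}^N$,
\[
 p(\xi)=\sum_{\substack{U\subseteq V\subseteq\{1,\dots,N\}\\|V|\leq e}}
 (-1)^{|V\setminus U|}\,p(1_U)\prod_{j\in V}\xi_j .
\]
The sum has at most $(2N+1)^e$ terms.
\end{fact}

We call the elements of $\cube$ \emph{positions}, identify them with
subsets of $\{1,\dots,d\}$, and write $\dist$ for Hamming distance.
For $X:\cube\to\mathbb{Q}$ and $y\in\cube$, let
$\chi_y(u)=(-1)^{|y\cap u|}$ and $\hat X(y)=\sum_u\chi_y(u)X(u)$.
The next lemma says that a shift of the hypercube is a short-range map
plus a map of small rank.

\begin{lemma}\label{lemm:shift}
Let $\sigma\in\cube$, and let $\rho\geq1$ be an integer.
In time $2^{O(d)}\poly(\rho)$ we can compute a set $Y\subseteq\cube$ with
$|Y|\leq2^{d+1}\exp(-2\rho^2/d)$, and rational numbers $a_{v,u}$ and
$b_{v,y}$, such that for all $X$ and $v$,
\[
 X(v\oplus\sigma)=\sum_{u:\,\dist(u,v)\leq2\rho}a_{v,u}X(u)
 +\sum_{y\in Y}b_{v,y}\hat X(y).
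\]
\end{lemma}
\begin{proof}
Define operators $T_j$ by $(T_jX)(v)=X(v\oplus\{j\})$, and let
$R=\sum_{j\in\sigma}(I-T_j)/2$.
The character $\chi_y$ is an eigenvector of $R$ with eigenvalue
$|y\cap\sigma|$, and an eigenvector of the shift by $\sigma$ with
eigenvalue $(-1)^{|y\cap\sigma|}$.
By interpolation, there is a polynomial $g$ of degree at most $2\rho$ with
$g(j)=(-1)^j$ for all integers $j$ such that $|j-|\sigma|/2|\leq\rho$.
Let $Y$ be the set of $y$ for which $|y\cap\sigma|$ is outside this range.
Fact~\ref{fact:tail} gives the bound on $|Y|$.

The operator $g(R)$ is a polynomial of degree at most $2\rho$ in the $T_j$.
So $(g(R)X)(v)$ involves only values of $X$ within distance $2\rho$ of $v$.
Moreover, $g(R)$ agrees with the shift on $\chi_y$ for every $y\notin Y$.
Expanding $X=2^{-d}\sum_y\hat X(y)\chi_y$, we obtain the identity with
$b_{v,y}=2^{-d}\chi_y(v)\bigl((-1)^{|y\cap\sigma|}-g(|y\cap\sigma|)\bigr)$.
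\qed
\end{proof}

The next result is needed only for Theorem~\ref{theo:lower}, and we state
just the part that we use.
A \emph{projection} is a map in which each output bit is an input bit, its
negation, or a constant.

\begin{theorem}[Ben-Sasson and Viola \cite{BV14}]\label{theo:bv}
Let $Q\in\NTIME(2^n)$.
Given an input of length $n$, one can compute in time $\poly(n)$ an integer
$r\leq n+O(\log n)$, projections $q_1,\dots,q_p:\{0,1\}^r\to\{0,1\}^r$,
and a 3-CNF formula $\psi$ on $p$ variables, with the following property.
The input is in $Q$ if and only if there is $\pi:\{0,1\}^r\to\{0,1\}$ such
that $\psi(\pi(q_1(z)),\dots,\pi(q_p(z)))=1$ for all $z\in\{0,1\}^r$.
\end{theorem}

\section{Counting the solutions of a constraint system}

In this section we prove Theorems~\ref{theo:main} and~\ref{theo:subexp}.
Let $\varphi$ have arity at most $a$ and length at most $L$, where
$L\geq n$.
The algorithm has two integer parameters $d,w\geq1$.
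We put $K=2^d$ and $t=2^w$, and assume that
\begin{equation}\label{eq:assume}
 K\text{ divides }n,\qquad 1\leq a\leq n/K^2,\qquad t\leq L.
\end{equation}
We also put
\begin{equation}\label{eq:param}
 r=2\left\lceil\sqrt{2wd}\,\right\rceil,\qquad
 \tau=\left\lceil\sqrt{2r(w+1)}\,\right\rceil\leq10\,(w^3d)^{1/4}.
\end{equation}
The first step makes every read short, with the help of a few linear forms.

\begin{lemma}\label{lemm:local}
In time $\poly(L)$ we can assign a position to each variable and each
constraint, and compute linear forms $\ell_1,\dots,\ell_\nu$ with
$\nu\leq3L/t$, so that the following hold.
\begin{enumerate}
\item[(i)] Each position holds exactly $n/K$ variables.
\item[(ii)] Each $\ell_h$ is a signed sum of at most $K$ variables.
\item[(iii)] For each read $(i,j)$ we have computed an identity of linear
forms
\[
 x_j=\sum_{j'=1}^na^{ij}_{j'}x_{j'}+\sum_{h=1}^\nu b^{ij}_h\ell_h(x)
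\]
with rational coefficients, where $a^{ij}_{j'}=0$ unless the positions of
$f_i$ and $x_{j'}$ are within distance $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Place the variables in any way that satisfies (i).
At most $L/t$ variables occur in more than $t$ constraints.
We add each of them to the list of forms, which gives (iii) for their reads.
From now on we count only the other reads.
If $L_u$ of them have their variable at position $u$, then $L_u\leq tn/K$.

Let $N(v,u)$ be the number of reads by constraints at $v$ of variables at
$u$.
We place the constraints one by one, each time minimizing
$\sum_{v,u}N(v,u)^2$.
Suppose that $f_i$ has $n_i(u)$ reads at $u$.
Placing it at $v$ increases the sum by
$\sum_u(2N(v,u)n_i(u)+n_i(u)^2)$, and the best choice of $v$ is no worse
than the average, which is
\[
 \sum_u\Bigl(\frac2K\,n_i(u)\sum_{i'<i}n_{i'}(u)+n_i(u)^2\Bigr).
\]
Summing over $i$ and using (\ref{eq:assume}), we end with
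\[
 \sum_{v,u}N(v,u)^2\leq\frac1K\sum_uL_u^2+aL\leq\frac{2tnL}{K^2}.
\]
Let $M=\lceil t^2n/K^2\rceil\leq2t^2n/K^2$.
For each pair $(v,u)$, number its reads in any order.
Since $N-M\leq N^2/(4M)$ for every $N$, at most $L/(2t)$ reads in total
receive a number larger than $M$.
We add the variables of these reads to the list of forms as well.

For $\sigma\in\cube$ and $1\leq p\leq M$, let $X_{\sigma,p}(u)$ be the
variable of the $p$-th read of the pair $(u\oplus\sigma,u)$, or $0$ if
there is no such read.
Thus $X_{\sigma,p}(u)$ is $0$ or a variable placed at $u$.
Every read not yet treated, made by a constraint at some $v$, asks for
$X_{\sigma,p}(v\oplus\sigma)$ for some $\sigma$ and $p$.
Apply Lemma~\ref{lemm:shift} with $\rho=r/2$ to each $X_{\sigma,p}$, and
add the forms $\hat X_{\sigma,p}(y)$, $y\in Y$, to the list.
This gives (ii) and (iii).
Since $\rho^2\geq2wd$, the number of forms added in this step is at most
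\[
 KM\cdot2K\exp(-4w)\leq4t^2n\cdot t^{-5}\leq L/t.
\]
Altogether $\nu\leq3L/t$.
\qed
\end{proof}

Next we describe how the hypercube is sliced.

\begin{definition}\rm
A \emph{slicing} is a partition of $\{0,\dots,d\}$ into nonempty intervals
$I_1,\dots,I_k$, together with sets $J_g\subseteq I_g$, such that
$|j-j'|>\tau$ whenever $j\in J_g$ and $j'\in\{0,\dots,d\}\setminus I_g$.
Its \emph{weights} are $\eta_g=2^{-d}\sum_{j\in J_g}\binom dj$.
\end{definition}

Given a slicing and a \emph{center} $s\in\cube$, we divide the instance as
follows.
The \emph{group} $G_g$ consists of the constraints whose distance from $s$
is in $I_g$.
The \emph{block} $A_g$ consists of the variables whose distance from $s$ is
in $J_g$.
The remaining variables form the \emph{shared set} $C$.
By Lemma~\ref{lemm:local}(i), $|A_g|=\eta_gn$ for every center.
If each group read only its own block and the shared set, then we could
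enumerate $x_C$ and handle the blocks separately.
The following lemma obtains almost the same running time for every
$\varphi$.

\begin{lemma}\label{lemm:main}
Assume (\ref{eq:assume}).
Given a slicing with weights $\eta_1,\dots,\eta_k$, we can compute
$\#\varphi$ in time
\[
 2^{\,(1-\sum_g\eta_g+\max_g\eta_g)\,n\,+\,O(E)},
 \qquad\text{where }E=a+K\log L+\frac Lt\log^2L .
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemm:local}, and write $\ell=(\ell_1,\dots,\ell_\nu)$.
We say that a center $s$ \emph{stretches} a pair of positions $u,v$ if
$|\dist(s,u)-\dist(s,v)|>\tau$.
For a uniformly random $s$, the difference $\dist(s,u)-\dist(s,v)$ is a sum
of $\dist(u,v)$ independent uniform signs.
By Fact~\ref{fact:tail} and (\ref{eq:param}), a pair at distance at most
$r$ is therefore stretched by at most
\begin{equation}\label{eq:stretch}
 2K\exp(-\tau^2/(2r))\leq2K\exp(-w-1)\leq K/t
\end{equation}
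centers.

\medskip\noindent\emph{Splitting the product among the centers.}
Introduce indeterminates $z=(z_1,\dots,z_\nu)$, and an indeterminate
$\theta_s$ for each center $s$.
Let $\theta^{i,j'}$ be the product of $\theta_s$ over all $s$ that stretch
the positions of $f_i$ and $x_{j'}$.
For each read $(i,j)$ define
\[
 y_{ij}=\sum_{j'}a^{ij}_{j'}\,\theta^{i,j'}x_{j'}+\sum_hb^{ij}_hz_h,
\]
and let
\[
 \Phi(x,z,\theta)=\prod_{i=1}^m\tilde f_i\bigl((y_{ij})_{j\in S_i}\bigr).
\]
If $z=\ell(x)$ and all $\theta_s$ are $1$, then $y_{ij}=x_j$.
Hence $\Phi(x,\ell(x),\mathbf1)=\prod_if_i(x_{S_i})$ for Boolean $x$.

As a polynomial in the $y_{ij}$, the product $\Phi$ has degree at most $L$.
So it has degree at most $L$ in each $\theta_s$, and by (\ref{eq:stretch})
its total degree in $\theta$ is at most $LK/t$.
There are $K$ centers, so in every monomial of $\Phi$ some $\theta_s$ has
exponent at most
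\[
 e=\lfloor L/t\rfloor .
\]
Fix an order of the centers.
Let $\mathcal M_s$ be the set of monomials in $\theta$, with all exponents
at most $L$, for which $s$ is the first center with exponent at most $e$.
For a polynomial $P$ of degree at most $L$ in each $\theta_{s'}$, let
$\Lambda_s(P)$ be the sum of the coefficients in $P$ of the monomials of
$\mathcal M_s$.
These coefficients may be polynomials in other indeterminates.
Each monomial in $\theta$ that occurs in $\Phi$ lies in exactly one
$\mathcal M_s$, and so
\begin{equation}\label{eq:split}
 \#\varphi=\sum_{s\in\cube}\ \sum_{x\in\{0,1\}^n}
 \Lambda_s\bigl(\Phi(x,\ell(x),\cdot)\bigr).
\end{equation}
By Lagrange interpolation, there are rational numbers $\lambda_{s,\theta}$,
independent of $P$, such that
\begin{equation}\label{eq:lagrange}
 \Lambda_s(P)=\sum_{\theta\in\{0,\dots,L\}^K}\lambda_{s,\theta}P(\theta).
\end{equation}
They can be computed in time $L^{O(K)}$.

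\medskip\noindent\emph{Separating the blocks.}
Fix $s$, and let $G_g$, $A_g$ and $C$ be the groups, blocks and shared set
for this center.
For each $g$ and each variable $x_{j'}$ in a block other than $A_g$,
introduce a new indeterminate $\xi_{g,j'}$.
There are at most $kn$ of these.
In every $y_{ij}$ with $f_i\in G_g$, replace each such $x_{j'}$ by
$\xi_{g,j'}$.
Let
\[
 \Psi_g(x_C,x_{A_g},\xi,z,\theta)
\]
be the product of the resulting polynomials $\tilde f_i$ over
$f_i\in G_g$.
Substituting $x_{j'}$ for every $\xi_{g,j'}$ turns $\prod_g\Psi_g$ back
into $\Phi$.

By the definition of a slicing, $s$ stretches the positions of a constraint
in $G_g$ and a variable in a block other than $A_g$.
Thus every occurrence of $\xi_{g,j'}$ in a form $y_{ij}$ is multiplied by
$\theta_s$.
In each monomial of $\prod_g\Psi_g$, the degree in $\xi$ is therefore at
most the exponent of $\theta_s$.
It follows that $\Lambda_s(\prod_g\Psi_g)$ has degree at most $e$ in $\xi$.
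Apply Fact~\ref{fact:mobius} to this polynomial at the point
$\xi_{g,j'}=x_{j'}$, and then use (\ref{eq:lagrange}).
For Boolean $x$ and any $z$, we get
\begin{multline*}
 \Lambda_s\bigl(\Phi(x,z,\cdot)\bigr)\\
 =\sum_{\theta}\lambda_{s,\theta}
 \sum_{\substack{U\subseteq V\\|V|\leq e}}(-1)^{|V\setminus U|}
 \prod_{g=1}^k\Bigl(\mu_{V,g}(x_{A_g})\,
 \Psi_g(x_C,x_{A_g},1_U,z,\theta)\Bigr).
\end{multline*}
Here $V$ ranges over sets of indices $(g',j')$ of $\xi$, and $\mu_{V,g}$ is
the product of $x_{j'}$ over those $(g',j')\in V$ with $x_{j'}\in A_g$.

For fixed $x_C$, the blocks now interact only through $z=\ell(x)$.
For a set $A$ of variables, let $\ell(x_A)$ denote the value of $\ell$ when
all variables outside $A$ are zero.
Then $\ell(x)=\ell(x_C)+\sum_g\ell(x_{A_g})$, and each $\ell(x_{A_g})$ lies
in $\{-K,\dots,K\}^\nu$ by Lemma~\ref{lemm:local}(ii).
We group the assignments by these $k$ vectors.
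Equation (\ref{eq:split}) becomes
\begin{equation}\label{eq:final}
 \#\varphi=\sum_s\sum_\theta\lambda_{s,\theta}
 \sum_{\substack{U\subseteq V\\|V|\leq e}}(-1)^{|V\setminus U|}
 \sum_{x_C}\ \sum_{z^{(1)},\dots,z^{(k)}}\ \prod_{g=1}^kW_g,
\end{equation}
where each $z^{(g)}$ ranges over $\{-K,\dots,K\}^\nu$, and
\begin{equation}\label{eq:block}
 W_g=\sum_{x_{A_g}:\ \ell(x_{A_g})=z^{(g)}}\mu_{V,g}(x_{A_g})\,
 \Psi_g\Bigl(x_C,\,x_{A_g},\,1_U,\,
 \ell(x_C)+\sum_{g'}z^{(g')},\,\theta\Bigr).
\end{equation}
The algorithm in Fig.~\ref{fig:count} evaluates (\ref{eq:final}) directly.

\medskip\noindent\emph{Running time.}
Note that $k\leq d+1$ and $d\leq\log L$.
There are $K(L+1)^K$ pairs $(s,\theta)$, at most $(2kn+1)^e$ pairs $(U,V)$,
and $(2K+1)^{k\nu}$ tuples $(z^{(1)},\dots,z^{(k)})$.
The product of these numbers is $2^{O(E)}$.
There are $2^{(1-\sum_g\eta_g)n}$ assignments $x_C$.
For each choice of all these data, we compute $W_1,\dots,W_k$ one after
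another by enumerating the at most $2^{\max_g\eta_gn}$ assignments to a
block.
Each evaluation of $\Psi_g$ takes $2^a\poly(L)$ operations.
All numbers that occur have $\poly(L)$ bits, since the coefficients from
Lemma~\ref{lemm:local} and the $\lambda_{s,\theta}$ have $\poly(L)$ bits
and a common denominator of that size.
This gives the stated bound.
\qed
\end{proof}

\begin{figure}[t]
\begin{quote}
$\texttt{COUNT}(\varphi)$ ~ // uses the parameters $d,w$ and a slicing\\[1ex]
\htab Compute positions, forms and identities by Lemma~\ref{lemm:local}\\
\htab $Z\leftarrow0$\\
\htab \textbf{for each} center $s\in\cube$\\
\htab\htab Form the groups $G_g$, the blocks $A_g$ and the shared set $C$\\
\htab\htab \textbf{for each} $\theta$, $(U,V)$, $x_C$ and
 $z^{(1)},\dots,z^{(k)}$ as in (\ref{eq:final})\\
\htab\htab\htab Compute $W_1,\dots,W_k$ separately by (\ref{eq:block})\\
\htab\htab\htab
 $Z\leftarrow Z+\lambda_{s,\theta}(-1)^{|V\setminus U|}W_1\cdots W_k$\\
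\htab Output $Z$
\end{quote}
\caption{Algorithm \texttt{COUNT}}\label{fig:count}
\end{figure}

It remains to choose the parameters and the slicing.
In both proofs below we may assume that $\gamma\leq1/2$ and that $n$ is
large.
We take $d=\lfloor(\gamma/2)\log n\rfloor$, so that
$n^{1-\gamma}\leq n/K^2$.
We add fewer than $K\leq n^{1/4}$ unused variables to make the number of
variables divisible by $K$.
This multiplies $\#\varphi$ by a known power of two, and the running time
by $2^{O(K)}$, which is absorbed in $2^{O(E)}$.

\begin{proof}[of Theorem~\ref{theo:main}]
We require $\delta_0\leq\gamma$, and take $L=\lceil n^{1+\delta}\rceil$ and
$w=\lceil2\delta\log n\rceil$.
Then (\ref{eq:assume}) holds, and $E=O(n^{1-\delta}\log^2n)$.
Use the slicing
\begin{align*}
 I_1&=\{j:j\leq d/2\}, & J_1&=\{j:j<d/2-\tau\},\\
 I_2&=\{j:j>d/2\},     & J_2&=\{j:j>d/2+\tau\},
\end{align*}
where $j$ ranges over $\{0,\dots,d\}$.
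The two weights are equal by symmetry; call them $\eta$.
Since $w/d\leq9\delta/\gamma$, the bound (\ref{eq:param}) gives
$\tau+1\leq11(9\delta/\gamma)^{3/4}d$.
This is at most $d/2$ if $\delta_0$ is small enough.
So $j=\lfloor d/2\rfloor+\tau+1$ belongs to $J_2$, and
Fact~\ref{fact:tail} gives
\[
 \log\frac1\eta\leq\frac{4(\tau+1)^2}d+\log(d+1)\leq c'\delta^{3/2}\log n,
\]
where $c'$ depends only on $\gamma$.
Decrease $\delta_0$ so that $c'\sqrt{\delta_0}\leq1/2$.
Then $\eta n\geq n^{1-\delta/2}$, and hence $E=o(\eta n)$.
By Lemma~\ref{lemm:main}, the running time is
$2^{n-\eta n+O(E)}\leq2^{n-\eta n/2}$.
The theorem follows with $c=2c'$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{theo:subexp}]
Take $L=\lceil2\Delta n\rceil$ and
$w=\lceil\log\Delta+3\log\log n\rceil$.
Then $E=O(n/\log n)$.
Also $w=o(d^{1/3})$, so $\tau=o(\sqrt d)$ by (\ref{eq:param}).
Let $B=\lceil(\tau\sqrt d)^{1/2}\rceil$, which is at least $2\tau$.
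For an offset $b\in\{0,\dots,B-1\}$ and integers $g$, intersect
$\{0,\dots,d\}$ with the intervals
\[
 I_g=[\,b+gB,\ b+(g+1)B\,),\qquad
 J_g=[\,b+gB+\tau,\ b+(g+1)B-\tau\,).
\]
After discarding the empty $I_g$, we have a slicing.
Each integer lies outside all the $J_g$ for exactly $2\tau$ of the $B$
offsets.
So some offset has $1-\sum_g\eta_g\leq2\tau/B$, and we find it by trying
them all.
By Fact~\ref{fact:tail}, every $\eta_g$ is at most $B/\sqrt d$.
Both bounds are $O((\tau/\sqrt d)^{1/2})$.
Lemma~\ref{lemm:main} gives time $2^{O(n(w^3/\log n)^{1/8})}=2^{o(n)}$.
\qed
\end{proof}

\section{Circuits and branching programs}

In each model we enumerate the values at a few places in the computation.
Checking that these values are correct is a constraint system.
Constraints that depend on no variable are evaluated at once and removed.

\begin{proof}[of Theorem~\ref{theo:circuit}]
Let $c$ and $\delta_0$ be the constants of Theorem~\ref{theo:main} for
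$\gamma=1/4$, and let
\[
 c_0=\min\{1/8,\ \delta_0/3,\ 1/(108c^2)\}.
\]
Put $F=n^{2\delta}$.
Call a gate \emph{heavy} if it is the output gate or has fan-in greater
than $F$, and \emph{huge} if it has fan-in greater than $\sqrt n$.
Huge gates are heavy, and there are at most $n^{1-\delta}+1$ heavy gates.
Divide the input wires of each huge gate into bundles of at most $\sqrt n$
wires, using $O(n^{1/2+\delta})$ bundles in total.

A \emph{guess} specifies the output bit of each heavy gate and the weighted
sum of each bundle.
We keep only those guesses in which the output gate has value $1$, and the
bit of each huge gate agrees with the sums of its bundles.
A weighted sum has $O(n^{1/4})$ bits, and $\delta\leq1/8$.
So the number of guesses is
\[
 2^{O(n^{1-\delta}+n^{3/4+\delta})}=2^{O(n^{1-\delta})}.
\]

Fix a guess, and replace each wire that leaves a heavy gate by the guessed
bit.
Every wire then carries a function of at most $F^D$ inputs, because all
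gates that still contribute to it have fan-in at most $F$.
For each heavy gate that is not huge, form the constraint that it produces
its guessed bit.
For each bundle, form the constraint that it produces its guessed sum.
By induction in topological order, an input satisfies all these constraints
if and only if the guess lists the true values on that input.
Thus the number of satisfying assignments of the circuit is the sum, over
all guesses, of the numbers of solutions of these systems.

Each system has arity at most $\sqrt n\,F^D\leq n^{3/4}$ and length at most
$n^{1+\delta}F^D\leq n^{1+3\delta D}$.
Its truth tables can be built in time $2^{O(n^{3/4})}$.
We have $3\delta D\leq\delta_0$ and
\[
 c\,(3\delta D)^{3/2}=c\,\delta\sqrt{27c_0}\leq\delta/2 .
\]
By Theorem~\ref{theo:main}, the total time is
$2^{n-n^{1-\delta/2}+O(n^{1-\delta})}=O(2^{n-n^{1-\delta}})$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{theo:bp}]
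Let $c$ and $\delta_0$ be the constants of Theorem~\ref{theo:main} for
$\gamma=\epsilon/2$.
Choose $0<\delta\leq\min\{\delta_0,\epsilon/8\}$ with
$c\delta^{3/2}\leq\epsilon/8$.
Cut the program into $O(n^{\gamma+\delta})$ segments of at most
$n^{1-\gamma}$ steps each.
Enumerate the states at the ends of the segments, requiring the last one to
be accepting.
The number of choices is
\[
 2^{O(n^{\gamma+\delta}\cdot n^{1-\epsilon})}=2^{O(n^{1-3\epsilon/8})}.
\]
For each choice, let the constraint of a segment say that the segment leads
from its chosen initial state to its chosen final state, where the first
segment begins in the start state.
An accepted input satisfies exactly one of these systems, and a rejected
input satisfies none.
Each system has arity at most $n^{1-\gamma}$ and length at most
$n^{1+\delta}$, and its tables can be built in time $2^{O(n^{1-\gamma})}$.
By Theorem~\ref{theo:main}, the total time is
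$2^{n-n^{1-\epsilon/8}+O(n^{1-3\epsilon/8})}=O(2^{n-n^{1-\epsilon/4}})$.
For the second statement, use Theorem~\ref{theo:subexp} instead.
\qed
\end{proof}

A formula with $L$ leaves over any binary basis can be evaluated by an
oblivious program of length $L$ and width $\poly(L)$, by always evaluating
the larger subformula first.
So \#SAT for such formulas of size $n\cdot2^{o((\log n)^{1/3})}$ takes time
$2^{o(n)}$.

Finally we derive the lower bounds.
The argument is that of Williams~\cite{Wil13} and of Ben-Sasson and
Viola~\cite{BV14}.
We include it because our circuits and programs may have descriptions of
superpolynomial size.

\begin{proof}[of Theorem~\ref{theo:lower}]
By the nondeterministic time hierarchy theorem~\cite{Zak83}, there is a
unary language $Q\in\NTIME(2^n)\setminus\NTIME(2^n/n)$.
For $1^n\in Q$, let $\pi_n:\{0,1\}^r\to\{0,1\}$ be the lexicographically
first function that satisfies the condition of Theorem~\ref{theo:bv}.
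Encode each pair $(n,z)$ with $z\in\{0,1\}^r$ as a self-delimiting binary
code of $n$, followed by $z$, padded with zeros to a length $N=N(n)$ with
$n\leq N\leq n+O(\log n)$.
Let $H$ consist of the encodings of the pairs with $1^n\in Q$ and
$\pi_n(z)=1$.
We can compute $\pi_n$ bit by bit, with $\mathsf{NP}$ queries of length
$2^{O(n)}$.
Hence $H\in\ENP$.

Suppose that (i) or (ii) fails, so that $H$ has circuits or programs of the
stated kind for all large lengths.
The constants will be fixed below.
On input $1^n$, nondeterministically guess such a circuit or program on $N$
inputs.
Its description has $2^{O(N^{1-\beta})}$ bits for some constant $\beta>0$.
Fixing the bits that encode $n$ and the padding, we obtain a function
$\pi:\{0,1\}^r\to\{0,1\}$.
For each clause of $\psi$, we test whether some $z$ falsifies it on
$\pi(q_1(z)),\dots,\pi(q_p(z))$, and we accept if no clause is ever
falsified.
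By Theorem~\ref{theo:bv} and the definition of $H$, this procedure accepts
exactly $Q$.

Each test asks whether a conjunction of three possibly negated copies of
the guessed object is satisfiable, where the inputs of each copy are
literals in $z$ or constants.
We regard it as a function of $N$ variables by adding unused ones.
The literals and constants can be absorbed into the weights and tables.

For (i), the conjunction is a general circuit of depth $D+1$ with at most
$3N^{1+c_1/D^3}+3$ wires.
Take $c_1=c_0/16$.
Then $c_1/D^3\leq c_0/(2(D+1)^3)$, and Theorem~\ref{theo:circuit} applies
for large $N$.
For (ii), let $\delta$ be half of the constant given by
Theorem~\ref{theo:bp} for $\epsilon/2$.
Running the three programs in succession, with one extra rejecting state,
gives an oblivious program of length at most $3N^{1+\delta}$ and width at
most $2^{N^{1-\epsilon}}+1$.
So Theorem~\ref{theo:bp} applies for large $N$.

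In either case the whole procedure takes nondeterministic time
$2^{N-N^{\Omega(1)}}$, which is $o(2^n/n)$ because $N\leq n+O(\log n)$.
This contradicts the choice of $Q$.
\qed
\end{proof}

\section{Conclusion}

Exhaustive search can be beaten deterministically, by a large margin, for
arbitrary constraints in which the variables are read $n^{\delta}$ times on
average.
The saving is enough to give polynomial lower bounds for $\ENP$ against
constant-depth circuits with symmetric gates and against oblivious
branching programs.

Three questions remain open.
The first is whether $\delta$ in Theorem~\ref{theo:circuit} can be made
independent of the depth.
The second is whether Theorem~\ref{theo:bp} extends to programs that are
not oblivious; Lemma~\ref{lemm:local} needs to know the reads in advance.
The third is whether constraint systems of length $n^{1+o(1)}$ can be
solved in time $2^{o(n)}$.

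\end{document}
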